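\documentclass[a4paper]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vf}{\mathbf f}
\newcommand{\vn}{\mathbf n}
\newcommand{\vw}{\mathbf w}
\newcommand{\vk}{\mathbf k}
\newcommand{\ve}{\mathbf e_3}
\newcommand{\bS}{\mathbb S}
\newcommand{\bE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Ov}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fluid--structure interactions involving air]{On weak solutions to fluid--structure interactions\\ involving air and other gases with $\gamma\ge 4/3$}
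\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak solutions for a three-dimensional viscous isentropic gas interacting with an elastic plate, for every adiabatic exponent $\gamma\ge4/3$ and all data of finite energy. They exist until the plate touches the opposite wall. Earlier results need $\gamma>3/2$ and thus exclude air. The theorem covers the undamped Kirchhoff plate in cylindrical bending, strain-gradient plates with rotational inertia or damping, and plates with finitely many modes. The main step is to show that neither kinetic energy nor pressure can concentrate on a moving no-slip wall.

\medskip
\noindent\textsc{Keywords:} fluid--structure interaction, compressible Navier--Stokes, diatomic gases, weak solutions, compensated integrability

\noindent\textsc{MSC (2020):} 35Q30, 76N10, 74F10, 35R37
\end{abstract}

\maketitle

\section{Introduction}

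The interaction of a gas with a thin elastic wall is the basic problem of aeroelasticity \cite{Dow}. The gas is usually air, with adiabatic exponent $\gamma=7/5$. This value lies outside the three-dimensional theory of weak solutions. Breit and Schwarzacher \cite{BS} constructed weak solutions for a linear shell if $\gamma>12/7$. Trifunovi\'c and Wang \cite{TW} treated nonlinear plates in the same range and reached $\gamma>3/2$ with structural damping; see \cite{LMN} for slip conditions. The bound $3/2$ comes from the theory for rigid containers \cite{Lio,FNP}. On the numerical side, Schwarzacher and She \cite{SS} designed a stable, fully discrete scheme that is consistent with the weak formulation for all $\gamma>6/5$. So there is a scheme for air, but no large-data existence theorem for the problem it approximates.

Without a structure, the exponent $3/2$ was passed only recently. Hong, Peng and Zhu \cite{HPZ} obtained weak solutions on the torus for $\gamma>4/3$, and indicated an extension to smooth rigid containers. Liu and Zhang \cite{LZ} reached $\gamma>9/8$ in $\R^3$. In a rigid container it suffices to exclude concentrations in the interior, because the test functions vanish near the boundary. On an elastic wall they do not vanish. Kinetic energy that concentrates there would survive in the limit as a spurious compressive stress in the plate equation. The present paper excludes this.

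We write $x=(x',x_3)$ with $x'\in\Sigma=\R^2/\mathbb Z^2$. The plate is the graph of $h=H+\eta(t,x')$, where $H>0$ is fixed, and the gas fills
\[
\Omega(t)=\{x\in\Sigma\times\R:\ 0<x_3<h(t,x')\}.
\]
The density $\vr$, the velocity $\vu$ and the displacement $\eta$ solve
\begin{subequations}\label{pde}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)&=\Div\bS(\nabla\vu)+\vr\vf,\\
(1-\iota\Delta)\partial_t^2\eta-\vartheta\Delta\partial_t\eta+\alpha\Delta^2\eta-\beta\Delta\eta-\kappa\Delta^3\eta&=g+\ve\cdot\mathbf F,\label{plate}\\
\vu(t,x',0)=0,\qquad \vu(t,x',h(t,x'))&=\partial_t\eta(t,x')\,\ve .\label{kin}
\end{align}
\end{subequations}
Here $p(\vr)=a\vr^\gamma$ with $a>0$, and $\bS(\nabla\vu)=\mu(\nabla\vu+\nabla\vu^T)+\lambda\Div\vu\,\mathbb I$ with $\mu>0$ and $\mu+\lambda\ge0$. The force of the gas is $\mathbf F=(\bS-p\mathbb I)(\nabla h,-1)^T$, evaluated on the plate. We assume $\alpha>0$ and $\beta,\kappa,\iota,\vartheta\ge0$. The plate equation of \cite{SS} is the case $\kappa=\iota=\vartheta=0$.

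Clamping and kinematic constraints are encoded in a linear space $\mathcal V\subset C^\infty(\Sigma)$ of virtual displacements, against which \eqref{plate} is tested. We set
\begin{gather*}
\fm(\psi,\xi)=\int_\Sigma(\psi\xi+\iota\nabla\psi\cdot\nabla\xi),\qquad
\fd(\psi,\xi)=\vartheta\int_\Sigma\nabla\psi\cdot\nabla\xi,\\
\fk(\psi,\xi)=\int_\Sigma(\alpha\Delta\psi\Delta\xi+\beta\nabla\psi\cdot\nabla\xi+\kappa\nabla\Delta\psi\cdot\nabla\Delta\xi).
\end{gather*}
Let $V$ and $V_0$ be the completions of $\mathcal V$ with respect to $\fk+\fm$ and $\fm$. Our assumption on the structure is that, for all $\psi\in\mathcal V$,
\begin{equation}\label{S}\tag{S}
\|\psi\|_{C^{1,1/3}}\le C\|\psi\|_V,\qquad
\|\psi\|_{L^{32}}^2\le C\big(\fm(\psi,\psi)+\fd(\psi,\psi)+\|\psi\|_{H^{1/2}}^2\big).
\end{equation}
By Sobolev's embeddings, \eqref{S} holds in each of the following cases.
\begin{itemize}
\item[(A)] \emph{Cylindrical bending:} the elements of $\mathcal V$ depend on $x_1$ only. All of $\kappa,\iota,\vartheta$ may vanish. If $\mathcal V$ consists of the test functions on an interval, this is the clamped panel of flutter theory \cite{Dow}. The flow is fully three-dimensional.
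\item[(B)] \emph{Strain-gradient plates} \cite{PB} with rotational inertia or damping: $\kappa>0$ and $\iota+\vartheta>0$, with arbitrary $\mathcal V$.
\item[(C)] \emph{Modal plates:} $\dim\mathcal V<\infty$.
\end{itemize}

The \textbf{main result} is Theorem~\ref{main}: under \eqref{S}, problem \eqref{pde} has a weak solution for every $\gamma\ge4/3$ and all data of finite energy, up to contact. To our knowledge it is the first existence theorem for a three-dimensional fluid--structure interaction with large data and $\gamma<3/2$. The proof consists of four steps.
\begin{itemize}
\item[(a)] At most times, the pressure and the \emph{normal} kinetic energy at distance about $\eps$ from the plate have integral $O(\eps^{1/2})$. See Lemma~\ref{lem:normal}.
\item[(b)] A determinant estimate holds on flat boxes parallel to the plate. In it the tangential kinetic energy has a small weight, so that (a) can be inserted. See Lemma~\ref{lem:box}.
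\item[(c)] At most times, every small ball of radius $r$ has mass at most $r^{101/100}$, however close it is to the plate. This excludes concentrations. See Lemma~\ref{lem:balls} and Theorem~\ref{thm:apriori}.
\item[(d)] A Morrey bound on the density suffices for the effective viscous flux identity. See Lemma~\ref{lem:flux}.
\end{itemize}

The new contribution is the analysis at the wall in (a)--(c). Step (b) adapts Serre's compensated integrability \cite{Ser}, which is also the starting point of \cite{HPZ}. As in \cite{HPZ}, we pay for the viscosity by bounding the Hessian of the convex test function; a determinant estimate with viscous stress is also central in \cite{LZ}. Morrey bounds on the density were used against concentrations in the steady theory \cite{PS}. Step (d) is a counterpart of the compactness criterion of \cite{LZ}, with a Morrey bound in place of their fractional bound on the momentum. The remaining arguments follow \cite{Lio,Fei,FNP}.

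The theorem has a clear limitation. The Kirchhoff plate with unrestricted two-dimensional deflection, which is the three-dimensional model of \cite{BS,SS}, violates \eqref{S} and is not covered; see Remark~\ref{rem:kirchhoff}. We also make no claim about the convergence of the scheme of \cite{SS}.

The \textbf{plan of the paper} is as follows. Section~\ref{sec:pre} contains the definition of weak solutions, the main theorem and the tools. Section~\ref{sec:est} proves the a-priori estimates, and Section~\ref{sec:conv} passes to the limit. The approximate solutions are constructed in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection*{Weak solutions}
We consider forces $\vf\in L^\infty$ and $g\in L^2_{\rm loc}([0,\infty);L^2(\Sigma))$, and initial data
\begin{equation}\label{data}
\eta_0\in V,\quad H+\eta_0>0,\quad \eta_1\in V_0,\quad 0\le\vr_0\in L^\gamma(\Omega(0)),\quad |\mathbf q_0|^2/\vr_0\in L^1(\Omega(0)),
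\end{equation}
where $\mathbf q_0=0$ on $\{\vr_0=0\}$. With $\mathcal H(\vr)=a\vr^\gamma/(\gamma-1)$ the energy is
\[
\mathcal E=\int_{\Omega(t)}\Big(\tfrac12\vr|\vu|^2+\mathcal H(\vr)\Big)+\tfrac12\fm(\partial_t\eta,\partial_t\eta)+\tfrac12\fk(\eta,\eta),
\]
and $\mathcal E_0$ is the energy of the data. Densities and pressures are extended by zero to $\Sigma\times\R$. Velocities are extended by $\vu(x',2h-x_3)$ for $h<x_3<2h$, and by zero elsewhere. This extension is bounded in $H^1$ when $h$ is Lipschitz and positive.

\begin{Definition}[Weak solution]\label{def}
A triple $(\eta,\vr,\vu)$ is a weak solution on $[0,T_*)$ if the following holds for each $T<T_*$.
\begin{itemize}
\item[(i)] We have $\eta\in L^\infty(0,T;V)$, $\partial_t\eta\in L^\infty(0,T;V_0)$, $\vartheta\nabla\partial_t\eta\in L^2$, $\eta(0)=\eta_0$, and $h>0$ on $[0,T]\times\Sigma$. Moreover $\vr\ge0$, $\vr^\gamma+\vr|\vu|^2\in L^\infty L^1$, $\vu\in L^2H^1$, and \eqref{kin} holds in the sense of traces.
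\item[(ii)] Let $b(z)=z$, or let $b\in C^1$ with $b(0)=0$ and $b'$ compactly supported. Then for all $\varphi\in C^1_c([0,T)\times\Sigma\times\R)$,
\[
\int_0^T\!\!\int\Big(b(\vr)(\partial_t\varphi+\vu\cdot\nabla\varphi)+\big(b(\vr)-\vr b'(\vr)\big)\Div\vu\,\varphi\Big)=-\int b(\vr_0)\varphi(0).
\]
\item[(iii)] Let $\Psi\in C^1_c([0,T)\times\Sigma\times\R;\R^3)$ and $\psi\in C^1_c([0,T);V)$, with $\Psi=0$ on $\{x_3=0\}$ and $\Psi=\psi\ve$ on $\{x_3=h\}$. Then
\begin{multline}\label{mom}
\int_0^T\!\!\int_{\Omega(t)}\Big(\vr\vu\cdot\partial_t\Psi+\big(\vr\vu\otimes\vu+p(\vr)\mathbb I-\bS(\nabla\vu)\big):\nabla\Psi+\vr\vf\cdot\Psi\Big)\\
+\int_0^T\Big(\fm(\partial_t\eta,\partial_t\psi)-\fd(\partial_t\eta,\psi)-\fk(\eta,\psi)+\int_\Sigma g\psi\Big)=-\int\mathbf q_0\cdot\Psi(0)-\fm(\eta_1,\psi(0)).
\end{multline}
\item[(iv)] For almost every $t$,
\[
\mathcal E(t)+\int_0^t\Big(\int_{\Omega}\bS(\nabla\vu):\nabla\vu+\fd(\partial_t\eta,\partial_t\eta)\Big)\le\mathcal E_0+\int_0^t\Big(\int_\Omega\vr\vf\cdot\vu+\int_\Sigma g\,\partial_t\eta\Big).
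\]
\end{itemize}
\end{Definition}

\begin{Theorem}[Existence]\label{main}
Let $\gamma\ge4/3$ and assume \eqref{S}. For all data \eqref{data} there are $T_*\in(0,\infty]$ and a weak solution on $[0,T_*)$. If $T_*<\infty$, then $\min_\Sigma h(t,\cdot)\to0$ as $t\to T_*$.
\end{Theorem}

Since $u_1$ and $u_2$ vanish on $\partial\Omega$, integration by parts gives
\begin{equation}\label{korn}
\int_\Omega\bS(\nabla\vu):\nabla\vu=\int_\Omega\big(\mu|\nabla\vu|^2+(\mu+\lambda)|\Div\vu|^2\big).
\end{equation}
We call a pair $(\Psi,\psi)$ in (iii) \emph{simple} if $\Psi=0$ near $\{x_3=0\}$ and $\Psi=\psi\ve$ near $\{x_3=h\}$. A simple pair stays simple under uniformly small changes of $h$.

\subsection*{Notation}
We put $\nu=2\mu+\lambda$, and write $\vr(B)$ for the mass of a set $B$ at a given time. A bar denotes a weak limit. Fix a smooth radial probability density $\omega$ on $\R^3$ that is supported in $B_3$ and positive on $\Ov{B_2}$. We set $[v]_r=v*r^{-3}\omega(\cdot/r)$. The truncations are $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. The exponents $s$ and $q$ are always related by
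\[
\frac1q=\frac12+\frac1s,\qquad 6\le s\le\infty .
\]

\subsection*{Preliminary inequalities}
The first lemma is an elementary form of Adams' trace inequality \cite{Ada}.

\begin{Lemma}\label{lem:trace}
Let $\theta>6/s$, and let $\vr\ge0$ satisfy $\vr(B_r(x))\le Mr^{1+\theta}$ for all $x$ and all $r\le r_0$. Then
\[
\int\vr\,|Y-[Y]_{r_0}|^2\le CM\,r_0^{\theta-6/s}\,\|\nabla Y\|_{L^q}^2\qquad\text{for all }Y\in W^{1,q}.
\]
\end{Lemma}
\begin{proof}
On a ball $B$ of radius $r$, Poincar\'e's inequality gives $|[Y]_r-[Y]_{r/2}|\lesssim r^{1-3/q}\|\nabla Y\|_{L^q(4B)}$. Square this, multiply by $\vr(B)$ and sum over a cover with bounded overlap. As $q\le2$, we get
\[
\int\vr\,|[Y]_r-[Y]_{r/2}|^2\lesssim Mr^{\theta-6/s}\|\nabla Y\|^2_{L^q}.
\]
Now sum the square roots over $r=2^{-j}r_0$.
\end{proof}

We use three known facts.

\emph{Commutators.} On $\R^3$ let $\mathcal A=\nabla\Delta^{-1}$, $\mathcal R=\nabla\mathcal A$ and $\mathcal C(\mathbf v,c)=(\mathcal Rc)\mathbf v-\mathcal R(c\mathbf v)$. For $s<\infty$, by \cite{Cal,CM} and \cite{DL} respectively,
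\begin{equation}\label{comm}
\|\mathcal C(\mathbf v,c)\|_{W^{1,q}}+\|\Div([c]_r\mathbf v-[c\mathbf v]_r)\|_{L^q}\le C\|\mathbf v\|_{H^1}\|c\|_{L^s},
\end{equation}
and the second term tends to zero as $r\to0$.

\emph{Optimal transport} \cite{Bre,McC}. Let $F\ge0$ be integrable on $\R^4$ with compact support, and let $\mathcal K$ be a compact convex set with $|\mathcal K|=\int F>0$. Then there is a convex function $\Phi_0$ on $\R^4$ with $\nabla\Phi_0\in\mathcal K$ a.e.\ and $\det\nabla^2\Phi_0=F$ a.e.\ on $\{F>0\}$. Here $\nabla^2\Phi_0$ is the absolutely continuous part of the Hessian.

\emph{Renormalization.} A solution of the continuity equation with $\vr\in L^2_{\rm loc}$ and $\vu\in L^2H^1$ is renormalized \cite{DL}. Next, let $(\vr_n,\vu_n)$ be renormalized solutions on a bounded open set, with $\vr_n\rightharpoonup\vr$ in $L^1$ and $\vu_n\rightharpoonup\vu$ in $L^2H^1$. If
\begin{equation}\label{osc}
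\sup_k\limsup_n\|T_k(\vr_n)-T_k(\vr)\|_{L^m}<\infty\quad\text{for some }m>2,
\end{equation}
then $(\vr,\vu)$ is a renormalized solution; see \cite{Fei} and \cite[Lemma 3.8]{FN}.

\section{A-priori estimates}\label{sec:est}

Let $Q=\{(t,x):0<t<T,\ x\in\Omega(t)\}$. In this section we assume only that
\begin{equation}\label{eqs}
\partial_t\vr+\Div(\vr\vu)=0,\qquad \partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla P=\Div\bS(\nabla\vu)+\vr\vf\quad\text{in }\mathcal D'(Q),
\end{equation}
where $\vr\ge0$, $P\ge(1+\vr^{4/3})/C_0$ and $h\ge1/C_0$, and that
\begin{equation}\label{bounds}
\|\vr|\vu|^2+P\|_{L^\infty L^1}+\|\vu\|_{L^2H^1}+\|\vf\|_{L^\infty}+\|h\|_{L^\infty C^{1,1/3}}+\|\partial_th\|_{L^2L^{32}}\le C_0 .
\end{equation}
Constants may depend on $C_0,T,\mu,\lambda$. We write $d=h-x_3$ for the depth below the plate, and $\vn=\nabla d=(\nabla h,-1)$.

\begin{Theorem}[Exclusion of concentrations]\label{thm:apriori}
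Assume \eqref{eqs} and \eqref{bounds}.
\begin{itemize}
\item[(i)] Let $K\subset Q$ be compact. For $r\le r_K$,
\[
\int_0^T\sup_{x:\,(t,x)\in K}\vr(B_r(x))\,dt\le C\,r^{51/50},
\]
where $r_K>0$ depends on $K$ only through $\dist(K,\partial Q)$.
\item[(ii)] There is a function $\varpi$, depending only on $C_0,T,\mu,\lambda$, with $\varpi(\eps)\to0$ as $\eps\to0$ and
\[
\int_0^T\!\!\int_{\{0<d<\eps\}}\big(\vr|\vu|^2+P\big)\le\varpi(\eps).
\]
\end{itemize}
\end{Theorem}

\subsection{The normal stress near the plate}
We first discard the times at which the plate moves fast. For $\Lambda\ge1$ let $G$ be the set of all $t_0\in(1/\Lambda,T-1/\Lambda)$ such that
\[
\int_{(t_0-\tau,t_0+\tau)\cap(0,T)}\|\partial_th\|_{L^{32}}\,dt\le\Lambda\tau\quad\text{for all }\tau>0 .
\]
The maximal theorem gives $|(0,T)\setminus G|\le C/\Lambda$. On $\Sigma$ we have the interpolation inequalities
\[
\|v\|_\infty\lesssim\|v\|_{L^{32}}^{16/17}\|v\|_{W^{1,\infty}}^{1/17},\qquad
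\|\nabla v\|_\infty\lesssim\|v\|_\infty^{1/4}\|v\|_{C^{1,1/3}}^{3/4}.
\]
Hence, with $\tau_\eps=c_\Lambda\eps^{17/16}$ and $c_\Lambda$ small,
\begin{equation}\label{frozen}
\|h(t)-h(t_0)\|_\infty\le\frac{\eps}{100},\quad\|\nabla h(t)-\nabla h(t_0)\|_\infty\le C\eps^{1/4}\qquad\text{if }t_0\in G,\ |t-t_0|\le3\tau_\eps .
\end{equation}
For dyadic $\eps\le1$ we set $G_\eps=\{t\in(0,T):\dist(t,G)<\tau_\eps\}$ and
\[
N(\eps)=\int_{G_\eps}\int_{\Omega(t)\cap\{\eps\le d\le2\eps\}}\big(P+\vr(\vu\cdot\vn)^2\big).
\]

\begin{Lemma}[Normal stress]\label{lem:normal}
We have $N(\eps)\le C_\Lambda\eps^{1/2}$.
\end{Lemma}
\begin{proof}
Let $A$ be a large power of two, to be fixed at the end, and let $\eps$ be small in terms of $A$ and $\Lambda$. Fix $t_0\in G$. Mollify $h(t_0)$ with a radial kernel at scale $c\eps^{3/4}$, call the result $h_0$, and put $d_0=h_0-x_3$. If $c$ is small, then \eqref{bounds} and \eqref{frozen} give, for $|t-t_0|\le3\tau_\eps$,
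\begin{equation}\label{d0}
|d_0-d|\le\eps/50,\qquad|\nabla d_0-\vn|\le C\eps^{1/4},\qquad|\nabla^2d_0|\le C\eps^{-1/2}.
\end{equation}
Let $\phi$ vanish outside $[\eps/2,A\eps]$, equal $1$ at $5\eps$, and be affine on $[\eps/2,5\eps]$ and on $[5\eps,A\eps]$. Let $\chi(t)\in[0,1]$ equal $1$ for $|t-t_0|\le2\tau_\eps$, vanish for $|t-t_0|\ge3\tau_\eps$, and satisfy $|\chi'|\le2/\tau_\eps$.

The field $\Psi=\eps\chi^8\phi(d_0)\nabla d_0$ is Lipschitz and compactly supported in $Q$, so it is an admissible test function. Its gradient is
\[
\nabla\Psi=\eps\chi^8\big(\phi'(d_0)\nabla d_0\otimes\nabla d_0+\phi(d_0)\nabla^2d_0\big).
\]
Let $X_+$ and $X_-$ be the space-time integrals of $\chi^8(P+\vr(\vu\cdot\nabla d_0)^2)$ over $\{\eps/2<d_0<5\eps\}$ and $\{5\eps<d_0<A\eps\}$. Since $1\le|\nabla d_0|\le C$, the part of $\int(\vr\vu\otimes\vu+P\mathbb I):\nabla\Psi$ that contains $\phi'$ is at least $cX_+-CA^{-1}X_-$.

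At each time, the part that contains $\nabla^2d_0$ and the force term are $O(\eps^{1/2})$. The viscous term is at most $C\eps^{1/2}\|\nabla\vu\|_{L^2}$. For the time derivative we use $\vr^{4/3}\le C_0P$ and Young's inequality with exponents $2$, $8/3$ and $8$:
\[
|\vr\vu\cdot\partial_t\Psi|\le C_\Lambda\eps^{-1/16}\big(\chi^4\vr^{1/2}|\vu\cdot\nabla d_0|\big)\big(\chi^3\vr^{1/2}\big)
\le A^{-1}\chi^8\big(P+\vr(\vu\cdot\nabla d_0)^2\big)+C_{A,\Lambda}\eps^{-1/2}.
\]
At each time the support of $\Psi$ has volume at most $A\eps$. For large $A$ we conclude that
\[
X_+\le\frac CA\,X_-+C_{A,\Lambda}\,\eps^{1/2}\int_{|t-t_0|<3\tau_\eps}\big(1+\|\nabla\vu\|_{L^2}\big)\,dt .
\]
By \eqref{d0}, exchanging $\nabla d_0$ and $\vn$ in $X_\pm$ costs a factor $2$ and an error $C\eps^{1/2}\int\vr|\vu|^2$.

Now let $t_0$ run through a maximal $\tau_\eps$-separated subset of $G$. The intervals $|t-t_0|<2\tau_\eps$ cover $G_\eps$. The intervals $|t-t_0|<3\tau_\eps$ have bounded overlap and lie in $G_{\eps'}$ for all $\eps'\ge4\eps$. Summing, we get
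\[
N(\eps)\le\frac CA\sum_{4\eps\le\eps'\le A\eps}N(\eps')+C_{A,\Lambda}\,\eps^{1/2},
\]
where $\eps'$ is dyadic and $C$ does not depend on $A$. We have $\sum_{\eps'\le A\eps}(\eps')^{1/2}\le4(A\eps)^{1/2}$. Fix $A$ with $4CA^{-1/2}\le1/2$. The claim is trivial for $\eps$ bounded from below, and follows for the other $\eps$ by downward induction.
\end{proof}

\subsection{A determinant estimate on flat boxes}
Let $0<\ell\le L\le1/8$, and let $\xi\in\R^2$ with $|\xi|\le C_0$. A \emph{box} with slope $\xi$ is a set
\[
B=\{x:|\Theta(x-x_0)|_\infty<1\},\qquad\Theta\mathbf v=\Big(\frac{\mathbf v'}L,\ \frac{v_3-\xi\cdot\mathbf v'}{\ell}\Big).
\]
Its volume is $v=8L^2\ell$. We write $2B$ and $2I$ for concentric doubles. For a time interval $I$ of length $\tau$ we set
\[
W_B=\frac1\tau\int_{2I\times2B}\big(P+\ell^2\vr|\Theta\vu|^2\big).
\]
In $W_B$ the horizontal kinetic energy has the weight $(\ell/L)^2$.

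\begin{Lemma}[Box estimate]\label{lem:box}
Let $W>0$, and let $I$ have length $\tau=\ell(v/W)^{1/8}$. Consider $J$ boxes with the same $\ell$ and $L$, but possibly different slopes. Assume that the sets $2I\times2B$ lie in $Q$ and have bounded overlap, and that $\sum_BW_B\le W$. Then for $r\le c\ell$,
\[
\int_I\int_{\bigcup B}[\vr]_r^{5/3}\lesssim\tau\,\frac{v^{5/12}W^{5/4}}{\ell^2}+\tau^{1/2}\|\nabla\vu\|_{L^2(2I;L^2)}\,\frac{(JW)^{1/4}v^{11/12}}{\ell^{3/2}r^{1/2}} .
\]
\end{Lemma}
\begin{proof}
Fix one box and put $Z=\int_{I\times B}[\vr]_r^{5/3}$. We may assume $Z>0$. For $a_0>0$ let
\[
\mathcal K=[-a_0,a_0]\times\Theta^T[-1,1]^3,\qquad\text{so that }|\mathcal K|\approx a_0/v .
\]
Let $\Phi_0$ be the convex function that belongs to $\mathcal K$ and to $F=|\mathcal K|Z^{-1}[\vr]_r^{5/3}1_{I\times B}$. Let $\Phi$ be $[\Phi_0]_r$, mollified also in time with an even kernel of small width. Then $\Phi$ is smooth and convex in $(t,x)$, its space-time gradient lies in $\mathcal K$, and $|\nabla_x^2\Phi|\lesssim1/(\ell r)$.

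Take $\zeta\in C_c^\infty(2I\times2B;[0,1])$ with $\zeta=1$ on $\frac32I\times\frac32B$, $|\partial_t\zeta|\lesssim1/\tau$ and $\nabla\zeta\in C\,\Theta^T[-1,1]^3$. Consider the positive semidefinite $4\times4$ matrix
\[
\mathbb A=\vr\,(1,\vu)\otimes(1,\vu)+\operatorname{diag}(0,P,P,P).
\]
We test the two equations in \eqref{eqs} with $\zeta\partial_t\Phi$ and $\zeta\nabla\Phi$ and add the results:
\begin{equation}\label{serre}
\int\zeta\,\mathbb A:\nabla^2_{t,x}\Phi=-\int\mathbb A\nabla_{t,x}\zeta\cdot\nabla_{t,x}\Phi+\int\bS(\nabla\vu):\nabla(\zeta\nabla\Phi)-\int\zeta\vr\vf\cdot\nabla\Phi .
\end{equation}

\emph{The left-hand side.} We move the mollifiers to $\zeta\mathbb A$, discard the singular part of the Hessian of $\Phi_0$, and restrict to $I\times B$. By Fatou's lemma, the lower limit as the time mollification is removed is at least $\int_{I\times B}[\mathbb A]_r:\nabla^2_{t,x}\Phi_0$. The Schur complement formula and Jensen's inequality give
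\[
\det[\mathbb A]_r\ge[\vr]_r[P]_r^3\gtrsim[\vr]_r^5 .
\]
By the inequality of arithmetic and geometric means,
\[
\int_{I\times B}[\mathbb A]_r:\nabla^2_{t,x}\Phi_0\ge4\int_{I\times B}\big(F\det[\mathbb A]_r\big)^{1/4}\gtrsim(a_0/v)^{1/4}Z^{3/4}.
\]

\emph{The right-hand side.} H\"older's inequality gives
\[
\int_{2I\times2B}\vr\lesssim\tau W_B^{3/4}v^{1/4},\qquad\int_{2I\times2B}\vr|\Theta\vu|\lesssim\tau\ell^{-1}W_B^{7/8}v^{1/8}.
\]
We have $|\vu\cdot\nabla\zeta|+|\vu\cdot\nabla\Phi|\lesssim|\Theta\vu|$ and $|\nabla\zeta|+|\nabla\Phi|\lesssim1/\ell$. So the integrands of the first and third terms are bounded by a multiple of
\[
a_0\big(\vr/\tau+\vr|\Theta\vu|\big)+\vr|\Theta\vu|/\tau+\vr|\Theta\vu|^2+P/\ell^2 ,
\]
where we used $\vr\lesssim P$ for the force. For the viscous term, convexity gives $|\nabla_x^2\Phi|\le\Delta\Phi$. Therefore
\[
\int\zeta^2|\nabla_x^2\Phi|^2\lesssim\frac1{\ell r}\int\zeta\Delta\Phi=-\frac1{\ell r}\int\nabla\zeta\cdot\nabla\Phi\lesssim\frac{\tau v}{\ell^3r},
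\]
and $\int|\nabla\zeta|^2|\nabla\Phi|^2$ obeys the same bound. By the choice of $\tau$ and since $W_B\le W$, the right-hand side of \eqref{serre} is at most $C(a_0R_0+R_1)$, where
\[
R_0=W_B^{3/4}v^{1/4},\qquad R_1=\tau\ell^{-2}W_B^{7/8}W^{1/8}+\|\nabla\vu\|_{L^2(2I\times2B)}\Big(\frac{\tau v}{\ell^3r}\Big)^{1/2}.
\]

The choice $a_0=R_1/R_0$ yields
\[
Z\lesssim(vR_0)^{1/3}R_1=v^{5/12}W_B^{1/4}R_1 .
\]
Finally we sum over the boxes. We use $\sum W_B^{9/8}\le W^{9/8}$ for the first part of $R_1$. For the second part we use the Cauchy--Schwarz inequality and $\sum W_B^{1/2}\le(JW)^{1/2}$.
\end{proof}

We first apply the lemma to \emph{cubes} from a grid, with $\xi=0$ and $\ell=L=R:=r^{2/5}$. By \eqref{bounds} we may take for $W$ a fixed constant. Then $\tau\approx R^{11/8}$ and $J\lesssim R^{-3}$. The two quotients in the lemma are of order at most $R^{-3/4}$ and $(R/r)^{1/2}$, and both of these equal $r^{-3/10}$. Thus
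\begin{equation}\label{cubes}
\int_I\int_{\bigcup B}[\vr]_r^{5/3}\lesssim r^{-3/10}\,m(I),\qquad m(I):=|I|+|I|^{1/2}\|\nabla\vu\|_{L^2(2I;L^2)} .
\end{equation}
The sum of $m(I)$ over disjoint intervals of equal length is bounded. Also, $[\vr]_r\gtrsim r^{-3}\vr(B_r(x))$ on $B_r(x)$, and hence
\begin{equation}\label{ball}
\vr(B_r(x))^{5/3}\lesssim r^2\int_{B_r(x)}[\vr]_r^{5/3}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}(i)]
For small $r$ we cover the $r$-neighbourhood of $K$ by sets $I\times B$ as in \eqref{cubes} whose doubles lie in $Q$. By \eqref{cubes}, \eqref{ball} and H\"older's inequality in time, the integral in (i) is at most $Cr^{6/5}(r^{-3/10})^{3/5}=Cr^{51/50}$.
\end{proof}

\subsection{The mass of small balls near the plate}

\begin{Lemma}\label{lem:balls}
Let $Z_r$ be the set of $t\in G$ for which $\vr(B_r(x))>r^{101/100}$ for some $x$ with $x_3\ge1/(2C_0)$. If $r$ is small in terms of $\Lambda$, then $|Z_r|\le C_\Lambda r^{1/60}$.
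\end{Lemma}
\begin{proof}
In this proof constants may depend on $\Lambda$. A \emph{window} is an interval that meets $G$ and belongs to a partition of the time axis into intervals of equal length. We distinguish three ranges of depth.

\emph{Step 1: depth at least $Cr^{2/5}$.} Take windows of the length used in \eqref{cubes}. Since $R^{11/8}\ll\tau_R$, \eqref{frozen} shows that the plate moves by less than $R$ during $2I$. So, for a large constant $C_1$, the points with $t\in I$, $d\ge C_1R$ and $x_3\ge1/(4C_0)$ are covered by cubes with $2I\times2B\subset Q$. Summing \eqref{cubes} over the windows gives
\begin{equation}\label{far}
\int_G\int_{\{d\ge C_1R,\ x_3\ge1/(4C_0)\}}[\vr]_r^{5/3}\lesssim r^{-3/10}.
\end{equation}

\emph{Step 2: depth between $r^{3/4}$ and $C_1R$.} Let $\eps$ be dyadic with $r^{3/4}/2\le\eps\le C_1R$. We choose
\[
\ell=\eps/8,\qquad L=c\eps^{3/4},\qquad W=\eps^{1/2}r^{-1/25}.
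\]
Then $r\ll\ell$ and $v\approx\eps^{5/2}$. The windows of Lemma~\ref{lem:box} have length $\tau\lesssim\eps^{5/4}\ll\tau_{\eps/2}$, so $2I\subset G_{\eps/2}$.

Fix a window $I$ and $t_0\in I\cap G$. Cover $\Sigma$ with bounded overlap by squares of side $2L$. For a square with centre $x_0'$ put
\[
\xi=\nabla h(t_0,x_0'),\qquad d_\xi=h(t_0,x_0')+\xi\cdot(x'-x_0')-x_3 .
\]
Let $c$ be small. Over the doubled square and for $t\in2I$, \eqref{bounds} and \eqref{frozen} give $|d_\xi-d|\le\eps/50$ and $|\nabla d_\xi-\vn|\lesssim\eps^{1/4}$. Over each square we take the boxes $\{|d_\xi-j\ell|<\ell\}$ for $j=8,\dots,16$. These $J\lesssim\eps^{-3/2}$ boxes cover $\{\eps\le d\le2\eps\}$ during $I$. Their doubles stay in $\{\eps/2\le d\le4\eps\}$ during $2I$, and on them
\[
\ell^2|\Theta\vu|^2\lesssim(\vu\cdot\vn)^2+\eps^{1/2}|\vu|^2 .
\]
Hence Lemma~\ref{lem:normal} gives
\[
\sum_I\tau\sum_BW_B\lesssim N(\eps/2)+N(\eps)+N(2\eps)+\eps^{1/2}\lesssim\eps^{1/2}.
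\]
So the windows with $\sum_BW_B>W$ have total length $O(r^{1/25})$. On every other window, Lemma~\ref{lem:box} gives
\[
\int_I\int_{\{\eps\le d\le2\eps\}}[\vr]_r^{5/3}\lesssim\big(\eps^{-1/3}r^{-1/20}+\eps^{13/24}r^{-51/100}\big)\,m(I).
\]
We sum over $I$ and $\eps$. The first term is largest at $\eps\approx r^{3/4}$, where it is of order $r^{-3/10}$. The second is largest at $\eps\approx r^{2/5}$, where it is of order $r^{-88/300}\le r^{-3/10}$. Together with \eqref{far}, this gives a set $G'\subset G$ with
\begin{equation}\label{mid}
|G\setminus G'|\lesssim r^{1/25}|\log r|,\qquad\int_{G'}\int_{\{d\ge r^{3/4},\ x_3\ge1/(4C_0)\}}[\vr]_r^{5/3}\lesssim r^{-3/10}.
\end{equation}
Suppose that a ball as in the lemma lies in $\{d\ge r^{3/4}\}$ and has mass above $r^{101/100}$. By \eqref{ball}, the inner integral in \eqref{mid} is then at least $cr^{-19/60}$. So this happens on a set of times of measure $O(r^{1/60})$.

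\emph{Step 3: depth below $r^{3/4}$.} Every other ball lies in $\{d<2r^{3/4}\}$. Summing Lemma~\ref{lem:normal} over dyadic $\eps$ gives
\[
\int_G\int_{\{0<d<2r^{3/4}\}}P\lesssim r^{3/8}.
\]
By H\"older's inequality, $\vr(B_r)\lesssim r^{3/4}(\int_{B_r}P)^{3/4}$. So a mass above $r^{101/100}$ forces $\int_{B_r}P\gtrsim r^{26/75}$. This happens on a set of times of measure at most $Cr^{3/8-26/75}=Cr^{17/600}\le Cr^{1/60}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apriori}(ii)]
Fix $\Lambda$ and a small dyadic $r_0$, and let $\eps\le1/(4C_0)$. Let $t\in G$ lie in none of the sets $Z_r$ with $r\le r_0$ dyadic. Then $\vr1_{\{d<\eps\}}$ satisfies the hypothesis of Lemma~\ref{lem:trace} with $\theta=1/100$, $s=\infty$ and $M\lesssim1$. Moreover $\vr(\{d<\eps\})\lesssim\eps^{1/4}$ and $\|[\vu]_{r_0}\|_\infty^2\lesssim r_0^{-1}\|\vu\|_{H^1}^2$. Therefore
\[
\int_{\{0<d<\eps\}}\vr|\vu|^2\lesssim\big(r_0^{1/100}+\eps^{1/4}r_0^{-1}\big)\|\vu(t)\|_{H^1}^2 .
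\]
On $G$ the pressure is controlled by Lemma~\ref{lem:normal}. At all remaining times we use the $L^\infty L^1$ bound in \eqref{bounds}. Altogether,
\[
\int_0^T\!\!\int_{\{0<d<\eps\}}\big(\vr|\vu|^2+P\big)\lesssim\Lambda^{-1}+C_\Lambda\big(r_0^{1/60}+\eps^{1/2}\big)+r_0^{1/100}+\eps^{1/4}r_0^{-1}.
\]
Let first $\eps\to0$, then $r_0\to0$, and then $\Lambda\to\infty$.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{The approximate solutions}
Let $\Gamma=\max\{\gamma,6\}$. For $\delta\in(0,1]$ we set
\[
p_\delta(\vr)=a\vr^\gamma+\delta(\vr^2+\vr^\Gamma),\qquad\mathcal H_\delta(\vr)=\mathcal H(\vr)+\delta\Big(\vr^2+\frac{\vr^\Gamma}{\Gamma-1}\Big).
\]

\begin{Proposition}\label{prop:approx}
Let $V'\subset\mathcal V$ be a subspace of finite dimension, and let $\eta_0,\eta_1\in V'$ with $H+\eta_0>0$. Let $\vr_0$ be smooth and positive on $\Ov{\Omega(0)}$, and let $\mathbf q_0\in L^2$. Then there is a triple that satisfies Definition~\ref{def} on some $[0,T')$, with $V',p_\delta,\mathcal H_\delta$ in place of $V,p,\mathcal H$ and with \eqref{mom} for simple pairs. It satisfies $\vr\in L^\infty L^\Gamma$. If $T'<\infty$, then $\min h(t,\cdot)\to0$ as $t\to T'$.
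\end{Proposition}

The proof follows the scheme of \cite{FNP} and is given in Appendix~\ref{app}.

\subsection{The effective viscous flux}
The next lemma is local. We use it here and in the appendix. Let $O=I\times B$ with a small ball $B$. Fix $s\in[6,\infty)$ and $\theta>6/s$. Let $\vr_n,p_n,b_n\ge0$ and $\vu_n$ solve, in $\mathcal D'(O)$,
\begin{equation}\label{local}
\begin{gathered}
\partial_t(\vr_n\vu_n)+\Div(\vr_n\vu_n\otimes\vu_n)+\nabla p_n=\Div\big(\bS(\nabla\vu_n)+\bE_n\big)+\vr_n\vf,\\
\partial_t\vr_n+\Div(\vr_n\vu_n)=\Div\vk_n,\qquad\partial_tb_n+\Div(b_n\vu_n)=\fs_n+\Div\vk_n .
\end{gathered}
\end{equation}
Put $\mathcal M_n(t)=\sup_{x,\,r\le1}r^{-1-\theta}\vr_n(B_r(x)\cap B)$. We assume that
\begin{equation}\label{localb}
\|\vr_n|\vu_n|^2+\vr_n^{4/3}+p_n\|_{L^\infty L^1}+\|\vu_n\|_{L^2H^1}+\|\mathcal M_n\|_{L^1(I)}+\|b_n\|_{L^\infty L^s}+\|\fs_n\|_{L^2L^q}\le C,
\end{equation}
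and that $\bE_n\to0$ in $L^{4/3}L^{6/5}$. We also assume that either $\vk_n=0$, or $\vk_n\to0$ in $L^2(O)$ and $\vr_n\vu_n$ is bounded in $L^2(O)$. Passing to a subsequence, let $\vr,\vu,\Ov b,\Ov\fs$ be the weak limits.

\begin{Lemma}\label{lem:flux}
Under these assumptions the following holds.
\begin{itemize}
\item[(i)] $\vr_n\vu_n\to\vr\vu$ and $\vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu$ in $\mathcal D'(O)$.
\item[(ii)] $p_nb_n$ is bounded in $L^1_{\rm loc}(O)$.
\item[(iii)] Suppose also that $p_n\rightharpoonup\Ov p$ in $L^m_{\rm loc}$ and that $b_n$ is bounded in $L^{m'}_{\rm loc}$, for some $1<m<\infty$. Then for all $\zeta\in C_c^\infty(O)$,
\[
\lim_n\int\zeta\,(p_n-\nu\Div\vu_n)\,b_n=\int\zeta\,(\Ov p-\nu\Div\vu)\,\Ov b .
\]
\end{itemize}
\end{Lemma}
\begin{proof}
\emph{Step 1: products with the momentum.} By \eqref{local} and the Arzel\`a--Ascoli theorem, $\vr_n$, $\vr_n\vu_n$ and $b_n$ converge in $C_w(\Ov I;L^{4/3})$, $C_w(\Ov I;L^{8/7})$ and $C_w(\Ov I;L^s)$. Since $L^{4/3}$ embeds compactly into $H^{-1}$, we get $\vr_n\vu_n\to\vr\vu$ and $b_n\vu_n\to\Ov b\vu$ in distributions. By lower semicontinuity and Fatou's lemma, the limits obey the corresponding bounds in \eqref{localb}.

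Let $\zeta\in C_c^\infty(O)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:trace} give
\begin{equation}\label{pair}
\int|\zeta|\,\vr_n|\vu_n|\,|Y-[Y]_r|\lesssim r^{(\theta-6/s)/2}\int_I\mathcal M_n^{1/2}\|\nabla Y\|_{L^q}\lesssim r^{(\theta-6/s)/2}\|Y\|_{L^2W^{1,q}} ,
\end{equation}
and the same holds for $(\vr,\vu)$. Taking $r=1$, we see that $Y\mapsto\int\zeta\vr_n\vu_n\cdot Y$ is bounded on $L^2W^{1,q}$, uniformly in $n$. For fixed $r$, the functions $[\zeta\vr_n\vu_n]_r$ converge uniformly. With \eqref{pair} this shows that
\begin{equation}\label{prod}
\int\zeta\vr_n\vu_n\cdot Y_n\to\int\zeta\vr\vu\cdot Y\qquad\text{whenever }Y_n\rightharpoonup Y\text{ in }L^2W^{1,q}.
\end{equation}
Taking for $Y_n$ the localized components of $\vu_n$ proves (i).

\emph{Step 2: an identity.} We drop the index $n$. Choose $\zeta_1,\zeta_2\in C_c^\infty(B;[0,1])$ with $\zeta_1=1$ near the spatial support of $\zeta$, and $\zeta_2=1$ near the support of $\zeta_1$. Put $c=\zeta_1b$, $\tilde\vu=\zeta_2\vu$ and $\vw=\mathcal Ac$. On $I\times\R^3$ we have
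\[
\partial_tc+\Div(c\tilde\vu)=\tilde\fs+\Div(\zeta_1\vk),\qquad\tilde\fs=\zeta_1\fs+(b\vu-\vk)\cdot\nabla\zeta_1\in L^2L^q .
\]
Hence, on the support of $\zeta$,
\[
\partial_t\vw+(\vu\cdot\nabla)\vw=Y+\mathcal R(\zeta_1\vk),\qquad Y:=\zeta_1\big(\mathcal C(\tilde\vu,c)+\mathcal A\tilde\fs\big).
\]
By \eqref{comm}, $Y$ is bounded in $L^2W^{1,q}$. Also $\vw$ is bounded in $L^\infty W^{1,s}_{\rm loc}\subset L^\infty C^{1/2}_{\rm loc}$. For compactly supported $\Psi$ we have
\[
\int\bS(\nabla\vu):\nabla\Psi=\int\big(\nu\Div\vu\Div\Psi+\mu\curl\vu\cdot\curl\Psi\big).
\]
So the test function $\zeta\vw$ formally gives
\begin{equation}\label{id}
\int\zeta(p-\nu\Div\vu)\,b=\int\mathbf L\cdot\vw-\int\zeta\vr\vu\cdot\big(Y+\mathcal R(\zeta_1\vk)\big)+\int\bE:\nabla(\zeta\vw),
\end{equation}
where
\[
\mathbf L=-\vr\vu\,(\partial_t\zeta+\vu\cdot\nabla\zeta)-(p-\nu\Div\vu)\nabla\zeta+\mu\curl\vu\times\nabla\zeta-\zeta\vr\vf
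\]
is bounded in $L^1$.

To justify \eqref{id}, replace $c$ by $[c]_r$. The test function is then admissible. The function $[c]_r$ solves the same transport equation, with mollified data and the additional source $\Div([c]_r\tilde\vu-[c\tilde\vu]_r)$. This source tends to zero in $L^2L^q$. By \eqref{comm} and Step~1, all terms converge as $r\to0$, except possibly $\int\zeta p[c]_r$. For $\zeta\ge0$, Fatou's lemma gives \eqref{id} with ``$\le$''. All other terms are bounded uniformly in $n$, which proves (ii). If $p\in L^m_{\rm loc}$ and $b\in L^{m'}_{\rm loc}$, the remaining term converges too, and \eqref{id} holds for every $\zeta$.

\emph{Step 3: the limit.} Under the assumptions of (iii), the limit functions solve \eqref{local} with $\bE=0$ and $\vk=0$. So \eqref{id} holds for them as well, and we compare the right-hand sides. Since $c_n$ converges in $C_w(\Ov I;L^s)$ and $s>3$, we have $\vw_n\to\vw$ locally uniformly. By (i), $\mathbf L_n\to\mathbf L$ weakly as measures. Both $c_n$ and $\mathcal Rc_n$ converge strongly in $L^2H^{-1}_{\rm loc}$, so $Y_n\rightharpoonup Y$ in $L^2W^{1,q}$ and \eqref{prod} applies. The terms with $\vk_n$ and $\bE_n$ tend to zero.
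\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\emph{Step 1: approximation.} Let $V_n\subset\mathcal V$ be increasing subspaces of finite dimension whose union is dense in $V$. Choose data as in Proposition~\ref{prop:approx} with $\eta_{0,n}\to\eta_0$ in $V$, $\eta_{1,n}\to\eta_1$ in $V_0$, $\vr_{0,n}\to\vr_0$ in $L^\gamma$, and $\mathbf q_{0,n}/\sqrt{\vr_{0,n}}\to\mathbf q_0/\sqrt{\vr_0}$ in $L^2$. Then choose $\delta_n\to0$ so fast that the initial energies converge to $\mathcal E_0$. Let $(\eta_n,\vr_n,\vu_n)$ be the resulting solutions on $[0,T_n)$, and put $p_n=p_{\delta_n}(\vr_n)$.

The mass is conserved, so the energy inequality bounds the energy and the dissipation on bounded time intervals. Thus $h_n$ is bounded in $L^\infty V\cap W^{1,\infty}L^2$, and hence in a H\"older space in $(t,x')$. Extend $h_n$ constantly in time beyond $T_n$. A subsequence converges locally uniformly to some $h=H+\eta$. Let $T_*\in(0,\infty]$ be the first time at which $\min h=0$. For $T<T_*$ and large $n$, we have $T_n>T$, and $h_n$ is bounded from below on $[0,T]$. We work on such an interval and take a diagonal subsequence at the end.

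By \eqref{korn}, $\vu_n$ is bounded in $L^2H^1$. The graphs are uniformly Lipschitz, so the trace theorem bounds $\partial_th_n$ in $L^2H^{1/2}$. By \eqref{S} and since $\gamma\ge4/3$, the hypotheses of Section~\ref{sec:est} hold uniformly in $n$, with $P=1+p_n$.

Along a subsequence, $\vr_n\to\vr$ in $C_w([0,T];L^\gamma)$, $\vu_n\rightharpoonup\vu$ in $L^2H^1$, and $\vr_n\vu_n\rightharpoonup\vr\vu$. The continuity equation passes to the limit. So does \eqref{kin}, after the change of variables $x_3=y_3h_n$. Below, $Q$ is the space-time domain of the limit.

\emph{Step 2: the pressure in the interior.} Let $O\Subset Q$ be a cylinder. We sum Theorem~\ref{thm:apriori}(i) over dyadic radii and find that $\mathcal M_n$ is bounded in $L^1$ for $\theta=1/100$. So Lemma~\ref{lem:flux} applies with $s=1000$, $\bE_n=0$, $\vk_n=0$ and
\[
b_n=b(\vr_n),\qquad\fs_n=\big(b(\vr_n)-\vr_nb'(\vr_n)\big)\Div\vu_n,\qquad b(z)=(1+z)^{1/1000}.
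\]
It shows that $\vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu$ in $\mathcal D'(Q)$, and that $p_n(1+\vr_n)^{1/1000}$ is bounded in $L^1_{\rm loc}(Q)$. Consequently $p_n$ is bounded in $L^m_{\rm loc}(Q)$ for some $m>1$, and $p_n-p(\vr_n)\to0$ in $L^1_{\rm loc}(Q)$. Now Lemma~\ref{lem:flux}(iii) with $b=T_k$ gives
\begin{equation}\label{evf}
\Ov{p(\vr)T_k(\vr)}-\Ov{p(\vr)}\;\Ov{T_k(\vr)}=\nu\Big(\Ov{T_k(\vr)\Div\vu}-\Ov{T_k(\vr)}\Div\vu\Big)\quad\text{a.e.\ in }Q .
\end{equation}

\emph{Step 3: strong convergence of the density.} This is Feireisl's argument \cite{Fei}. We have
\[
a|T_k(y)-T_k(z)|^{\gamma+1}\le(p(y)-p(z))(T_k(y)-T_k(z)),
\]
and also $\Ov{p(\vr)}\ge p(\vr)$ and $\Ov{T_k(\vr)}\le T_k(\vr)$. So for $0\le\zeta\in C_c^\infty(Q)$, \eqref{evf} implies
\begin{equation}\label{osc2}
a\limsup_n\int\zeta\,|T_k(\vr_n)-T_k(\vr)|^{\gamma+1}\le\nu\int\zeta\Big(\Ov{T_k(\vr)\Div\vu}-\Ov{T_k(\vr)}\Div\vu\Big).
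\end{equation}
Since $T_k$ is bounded and $h_n\to h$ uniformly, we may let $\zeta\uparrow1_Q$ and extend both integrals to $(0,T)\times\Sigma\times\R$. The right-hand side is then at most $C\limsup_n\|T_k(\vr_n)-T_k(\vr)\|_{L^2}$. This proves \eqref{osc} with $m=\gamma+1$. We extend $(\vr_n,\vu_n)$ to negative times by $(\vr_{0,n},0)$, and conclude that the limit satisfies (ii) of Definition~\ref{def}.

Let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$, so that $zL_k'-L_k=T_k$. We subtract the equations for $L_k(\vr_n)$ and $L_k(\vr)$, integrate in space and let $n\to\infty$. By \eqref{osc2}, for almost every $t$,
\[
\int\big(\Ov{L_k(\vr)}-L_k(\vr)\big)(t)=\int_0^t\!\!\int\Big(T_k(\vr)\Div\vu-\Ov{T_k(\vr)\Div\vu}\Big)\le\int_0^t\!\!\int\big(T_k(\vr)-\Ov{T_k(\vr)}\big)\Div\vu .
\]
The function $T_k(\vr)-\Ov{T_k(\vr)}$ is $O(k^{1-\gamma})$ in $L^1$ and bounded in $L^{\gamma+1}$. So the right-hand side tends to zero as $k\to\infty$. Hence $\Ov{\vr\log\vr}=\vr\log\vr$, and by strict convexity $\vr_n\to\vr$ in $L^1$. With Step~2 we obtain $p_n\to p(\vr)$ in $L^1_{\rm loc}(Q)$.

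\emph{Step 4: the coupled momentum equation.} Let $(\Psi,\psi)$ be a simple pair for $h$, with $\psi$ taking values in some $V_j$. It is admissible for all large $n$. The tensors $\vr_n\vu_n\otimes\vu_n+p_n\mathbb I$ converge in $\mathcal D'(Q)$ and are bounded in $L^\infty L^1$. By Theorem~\ref{thm:apriori}(ii), their integrals over a thin layer below the plate are uniformly small. As $\Psi$ vanishes near the bottom, we get
\[
\int\big(\vr_n\vu_n\otimes\vu_n+p_n\mathbb I\big):\nabla\Psi\to\int\big(\vr\vu\otimes\vu+p(\vr)\mathbb I\big):\nabla\Psi .
\]
The other terms in \eqref{mom} converge by weak convergence.

It remains to admit all pairs. Let $\chi(x_3)$ be smooth, equal to $0$ near $x_3=0$, and equal to $1$ for $x_3\ge\frac12\min h$. Since $V\subset C^1$, approximating $\psi$ shows that \eqref{mom} holds for $(\psi\chi\ve,\psi)$ for every $\psi\in C^1_c([0,T);V)$. For a general pair, $\Psi_0=\Psi-\psi\chi\ve$ is $C^1$ and vanishes on both walls. Multiply it by cut-off functions of $d/\eps$ and $x_3/\eps$. The product is admissible after mollification. Its gradient is bounded, and its time derivative is bounded by $C(1+|\partial_th|)$, both uniformly in $\eps$. We have $\vr|\vu||\partial_th|\in L^1$, because $\vr\vu\in L^\infty L^{8/7}$ and $\partial_th\in L^2L^{32}$. So dominated convergence gives \eqref{mom} for $(\Psi_0,0)$.

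Finally, the energy inequality follows from \eqref{korn} and weak lower semicontinuity. \qed

\begin{Remark}\label{rem:kirchhoff}
The estimates use \eqref{S} only through the two bounds on $h$ in \eqref{bounds}. For a Kirchhoff plate with two-dimensional deflection, the energy controls $h$ only in $H^2(\Sigma)$. Its slope may then change by an amount of order one over an arbitrarily short distance, and the factor $\eps^{1/2}$ in Lemma~\ref{lem:normal} is lost. We do not know whether such a plate gains the missing regularity from its coupling with a gas with $\gamma<3/2$. We also do not claim that the exponent $4/3$ is optimal.
\end{Remark}

\subsection*{Conclusion}
We have shown that kinetic energy and pressure do not concentrate on a moving no-slip wall that satisfies \eqref{bounds}, see Theorem~\ref{thm:apriori}. This yields weak solutions with arbitrary finite energy for all $\gamma\ge4/3$ and all plates that satisfy \eqref{S}, see Theorem~\ref{main}. In particular, the three-dimensional flow of air along an undamped clamped panel has a weak solution up to contact.

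\appendix
\section{Proof of Proposition~\ref{prop:approx}: existence of approximate solutions}\label{app}

Here $\delta$ and $V'$ are fixed, constants may depend on them, and $p=p_\delta$. A hat denotes composition with the map $y\mapsto(y',y_3h(t,y'))$, defined on $\widehat\Omega=\Sigma\times(0,1)$. In the two limit passages we treat the time interval as in Step~1 of the proof of Theorem~\ref{main}. That is, we work on $[0,T]$ before the first contact of the limit.

\emph{Step 1: the Galerkin problem.} Let $X_N$ be increasing finite-dimensional spaces of smooth vector fields that vanish on $\partial\widehat\Omega$, with union dense among the $C^1$ fields that vanish there. Call $(\Psi,\psi)$ \emph{discrete} if $\psi\in V'$ and $\widehat\Psi-y_3\psi\ve\in X_N$. For $\sigma\in(0,1]$ we look for a discrete pair $(\vu,\partial_t\eta)$ and a density such that
\begin{equation}\label{A1}
\partial_t\vr+\Div(\vr\vu)=\sigma\Delta\vr\ \text{ in }\Omega(t),\qquad\partial_{\rm n}\vr=0\ \text{ on }\partial\Omega(t),\qquad\vr(0)=\vr_0 .
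\end{equation}
With $\bE=\sigma\,\vu\otimes\nabla\vr$, we also require, for all discrete pairs with $\widehat\Psi$ and $\psi$ independent of time,
\begin{multline}\label{A2}
\frac{d}{dt}\Big(\int_\Omega\vr\vu\cdot\Psi+\fm(\partial_t\eta,\psi)\Big)=\int_\Omega\Big(\vr\vu\cdot\partial_t\Psi+\big(\vr\vu\otimes\vu+p\mathbb I-\bS(\nabla\vu)-\bE\big):\nabla\Psi+\vr\vf\cdot\Psi\Big)\\
-\fd(\partial_t\eta,\psi)-\fk(\eta,\psi)+\int_\Sigma g\psi .
\end{multline}
The initial values are $\eta_0$, $\eta_1$ and discrete velocities that converge to $\mathbf q_0/\vr_0$ in $L^2$ as $N\to\infty$.

A continuous curve $\mathbf c(t)$ of coefficients of $(\vu,\partial_t\eta)$ determines $h$ and $\vu$. On $\widehat\Omega$, \eqref{A1} is then a linear, uniformly parabolic problem in divergence form. Its solution lies in $C_tL^2\cap L^2H^1$ and depends on $\mathbf c$ in a locally Lipschitz way, with constant $O(t_1^{1/2})$ on $[0,t_1]$. By the maximum principle it lies between $e^{-U}\min\vr_0$ and $e^{U}\max\vr_0$, where $U=\int_0^t\|\Div\vu\|_\infty$. So the mass matrix in \eqref{A2} is positive definite. For small $t_1$, the integrated form of \eqref{A2} is a fixed point equation for $\mathbf c$ with a contractive right-hand side. The solution has $\mathbf c\in H^1(0,t_1)$.

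Test \eqref{A2} with $(\vu,\partial_t\eta)$ and \eqref{A1} with $\mathcal H_\delta'(\vr)-|\vu|^2/2$. This gives (iv) of Definition~\ref{def} as an equality, with the additional term $\sigma\int_0^t\int\mathcal H_\delta''(\vr)|\nabla\vr|^2$ on the left. As long as $h$ is bounded from below, this bounds $\mathbf c$ in $L^2$. It therefore bounds $\vr$ from above and below, and then $\mathbf c$ in $L^\infty$. So the solution continues until contact. Testing \eqref{A1} with $1+\log\vr$ gives
\begin{equation}\label{A3}
\int(\vr\log\vr)(t)+\sigma\int_0^t\!\!\int\frac{|\nabla\vr|^2}{\vr}=\int\vr_0\log\vr_0-\int_0^t\!\!\int\vr\Div\vu .
\end{equation}
Hence $\sigma\iint(\vr^{-1}+1+\vr^{\Gamma-2})|\nabla\vr|^2\le C$, uniformly in $N$ and $\sigma$. It follows that $\bE$ is $O(\sigma^{1/2})$ in $L^2L^1$ and in $L^1L^{3/2}$. By interpolation,
\begin{equation}\label{A4}
\|\bE\|_{L^{4/3}L^{6/5}}+\|\sigma\nabla\vr\|_{L^2L^2}\le C\sigma^{1/2}.
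\end{equation}

\emph{Step 2: $N\to\infty$.} We work on $\widehat\Omega$. Since $\dim V'<\infty$, the functions $h_N$ converge uniformly with all their spatial derivatives, and $\partial_th_N$ converges weakly-$*$. By the Aubin--Lions lemma, $\widehat\vr_N$ converges in $L^2$. As $\widehat\vr_N^{\,\Gamma/2}$ is bounded in $L^\infty L^2\cap L^2H^1$, the density is bounded in $L^{5\Gamma/3}$. So the pressure converges in $L^1$.

By \eqref{A2}, the function $t\mapsto\int h_N\widehat\vr_N\widehat\vu_N\cdot\mathbf v$ is equicontinuous for each $\mathbf v\in\bigcup X_N$. Hence $h_N\widehat\vr_N\widehat\vu_N$ converges in $C_w([0,T];L^{12/7})$, and strongly in $L^2(H^1)^*$. So its products with $\widehat\vu_N$ and with $\partial_th_N$ converge weakly to the products of the limits.

The limit therefore satisfies \eqref{A1} weakly, the energy inequality, \eqref{A4}, and \eqref{A3} with ``$\le$''. Here $\bE$ now denotes the weak limit of $\bE_N$. The limit also satisfies \eqref{mom} with $\bS+\bE$ in place of $\bS$. By density, this holds for all pairs such that $\widehat\Psi-y_3\psi\ve$ belongs to $W^{1,\infty}(0,T;C^2)$ and vanishes on $\partial\widehat\Omega$. It then holds for all simple pairs.

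\emph{Step 3: $\sigma\to0$.} The densities are bounded in $L^\infty L^6$, so $\vr_\sigma(B_r)\lesssim r^{5/2}$ and $\vr_\sigma\vu_\sigma$ is bounded in $L^2$. By \eqref{A4}, Lemma~\ref{lem:flux} applies with
\[
b=\vr_\sigma,\qquad\fs=0,\qquad\vk=\sigma\nabla\vr_\sigma,\qquad s=6,\qquad\theta=3/2 .
\]
Part (ii) bounds $\vr_\sigma$ in $L^{\Gamma+1}_{\rm loc}(Q)$. Part (iii) with $m=1+1/\Gamma$, together with the monotonicity of $p$, gives
\[
\Ov{\vr\Div\vu}\ge\vr\Div\vu\quad\text{a.e.\ in }Q .
\]
The limit, extended by zero, solves the continuity equation and lies in $L^\infty L^6$. So it is renormalized, and it satisfies \eqref{A3} with $\sigma=0$. Comparing this with \eqref{A3} for $\vr_\sigma$ gives $\int(\Ov{\vr\log\vr}-\vr\log\vr)(t)\le0$. Thus $\vr_\sigma\to\vr$ in $L^1$, and the pressure converges in $L^1_{\rm loc}(Q)$.

The convective term is bounded in $L^\infty L^1\cap L^1L^2\subset L^{3/2}$, so it cannot concentrate. For the pressure near the plate we argue as in \cite{Kuk,BS}. Let $\chi(x_3)$ be as in Step~4 of the proof of Theorem~\ref{main}, and let $0\le\chi_0\in C_c^\infty(0,T)$. We test with $\psi=0$ and
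\[
\Psi=\chi_0(t)\chi(x_3)\big((d+\eps)^{9/10}-\eps^{9/10}\big)\ve .
\]
Its first derivatives in $t$ and $x$ are bounded in $L^\infty L^6$, uniformly in $\eps$ and $\sigma$. So all terms other than the pressure term are bounded. Letting $\eps\to0$, we get
\[
\int\chi_0\chi\,p(\vr_\sigma)\,d^{-1/10}\le C .
\]
Hence the pressure does not concentrate at the plate, and \eqref{mom} passes to the limit for simple pairs. The energy inequality follows by lower semicontinuity. \qed

\end{document}
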